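\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\d}{\mathbf{d}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\fp}{fp}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Convergence of marginal deformations]{Convergence of marginal deformations of rational conformal field theories}
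\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that conformal perturbation theory in exactly marginal directions converges at every unitary, modular invariant, strongly rational full conformal field theory. For fields of dimension below any given bound, one radius of convergence works for any number of fields in any positions. The result applies to all chiral and twisted chiral marginal directions of rational $N=(2,2)$ theories. In particular, the quintic Gepner model has a convergent deformation with $204$ parameters. The main ingredient is a bound on $n$-point functions, exponential in $n$, which follows from modular invariance and reflection positivity.
\end{abstract}

\maketitle

\section{Introduction}

In Problems 4.1 and 4.2 of \cite{H}, Huang asks about the local structure of the moduli space of two-dimensional conformal field theories. He asks whether the rational theories are isolated, when formal deformations converge, and how deformation theory extends from vertex algebras to genus-zero full conformal field theories. For rational vertex operator algebras one expects rigidity. Linshaw and Qi \cite{LQ} proved it for affine algebras at positive integer level, and Popov and Rastelli \cite{PR} for the Virasoro minimal models. For full theories the expectation is different. A field $\phi$ of weight $(1,1)$ whose beta function vanishes should generate a family of theories, obtained by inserting $\exp(t\int\phi\,d^2w)$ in correlation functions. This is how Calabi--Yau sigma models are expected to arise from the Gepner models \cite{Ge}.

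Such families are understood in special cases, for example current-current deformations \cite{Mo1} and Thirring-type models \cite{BFM}. For a general rational theory, the work we know of proceeds order by order in $t$. The equation for the $t$-derivative of the operator product expansion is due to Ranganathan, Sonoda and Zwiebach \cite{RSZ} and Guida and Magnoli \cite{GM}. Holland and Hollands \cite{HH} used it to prove associativity to all orders in $\varphi^4_4$ theory; see also \cite{Ho}. Low orders are studied in \cite{GGL,Ke}. Dixon \cite{Di} argued that the beta function vanishes in the supersymmetric directions of $N=(2,2)$ theories. Kriz \cite{Kr}, with a different notion of perturbative deformation, reports an obstruction at the Fermat quintic. We have not compared his notion with ours, for which there is no obstruction.

In this paper we prove that the series converge. Let $F$ be a unitary, modular invariant, strongly rational full conformal field theory, and fix $\Delta_0$. Theorems \ref{thm-stable} and \ref{thm-conv} give an $\varepsilon>0$ such that, along exactly marginal directions, all correlation functions of fields of dimension at most $\Delta_0$ converge for $|t|<\varepsilon$. The sums are conformally covariant in the sense of (A2) and (A3) below, and they satisfy the operator product expansion up to dimension $\Delta_0$ with a power-law remainder. Theorem \ref{thm-22} applies this to rational $N=(2,2)$ theories, including all Gepner models. No free field realization is needed.

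The proof has two parts. The first is the estimate
\begin{equation}\label{intro}
|\langle a_1(z_1)\cdots a_n(z_n)\rangle|\le\prod_{j=1}^n M_0^{1+\Delta_j}\,d_j^{-\Delta_j}\,\|a_j\|,
\end{equation}
where $\Delta_j$ is the dimension of $a_j$ and $d_j$ is the distance from $z_j$ to the nearest other point. For exponentials of a free boson this is an electrostatic inequality of the kind used in \cite{Fr}. We obtain it in general from the chessboard estimate of \cite{FILS}, applied at all scales of a randomly shifted dyadic grid, as in \cite{Ar}. The second part treats the flow in $t$ as a hierarchy of equations for remainders of the operator product expansion. We bound its solution by majorants, in the manner of Lanford \cite{La}.

The radius $\varepsilon$ depends on $\Delta_0$. So we do not obtain, at a fixed $t\ne0$, an algebra containing fields of all dimensions. We also do not prove reflection positivity or modular invariance of the deformed correlation functions.

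Section 2 lists the properties of correlation functions that we use. Section 3 constructs the formal deformation. Section 4 proves \eqref{intro}, and Section 5 proves convergence. Section 6 treats $N=(2,2)$ theories.

\section{Preliminaries}

\subsection{Theories over a base ring}
Fix an even integer $N>0$ and a vector space $F=\bigoplus_\lambda F_\lambda$, where $\lambda=(h,\bar h)\in(\frac1N\N)^2$ and $h-\bar h\in\frac12\Z$. Assume $\dim F_\lambda<\infty$ and $F_{0,0}=\C\one$. Vectors in $F_\lambda$ have \emph{dimension} $\Delta=h+\bar h$ and parity $2(h-\bar h)$. We write $P_\lambda$ and $P_\Delta$ for the projections.

Let $R$ be a finite-dimensional commutative local $\C$-algebra. A \emph{theory over $R$} consists of the following data. There are operators $D,\bar D,\Gamma$ on $F\otimes R$ of degrees $(1,0),(0,1),(0,0)$, with $\Gamma$ zero modulo the maximal ideal. There are even $R$-multilinear maps
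$$C(\ba,\bz)=C(a_1,z_1;\dots;a_n,z_n)\in\prod_\lambda F_\lambda\otimes R,\qquad n\ge1,$$
smooth in the distinct points $z_i\in\C$. For $q\in\C^\times$ put $q^{\d}=q^h\bar q^{\bar h}|q|^{2\Gamma}$. We require:
\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item $C$ is supersymmetric in the pairs $(a_i,z_i)$, $C(a,0)=a$, and inserting $(\one,z)$ does not change $C$.
\item $\partial_{z_i}C=C(\dots;Da_i,z_i;\dots)$ and $\sum_i\partial_{z_i}C=DC$. The same holds with bars.
\item $C(q^{\d}\ba,q\bz)=q^{\d}C(\ba,\bz)$.
\item Take finitely many disjoint circles that avoid the points, each enclosing at least one point, and assign a weight $\lambda$ to each. Working outwards, replace the contents of a circle with center $p$ by the insertion $(P_\lambda C(\cdots),p)$, where $C$ is applied to those contents with positions measured from $p$. Finally apply $C$. Then each component of the sum over all weights converges normally to that of $C(\ba,\bz)$.
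\end{enumerate}
Here normal convergence means that the suprema of the terms, over any compact set of allowed points and centers, are summable. The terms do not depend on the radii.

Put $Y(a,z)b=C(a,z;b,0)$, and let $a_{[k,l]}$ be the component of $Y(a,1)$ of degree $(k,l)$. The matrix entries of these operators are the \emph{structure constants}. By (A1) and (A2),
\begin{equation}\label{skew}
Y(a,z)b=\pm e^{zD+\bar z\bar D}Y(b,-z)a .
\end{equation}
Call $a$ \emph{holomorphic} if $\bar Da=0$. Then the components of $C(a,z;\dots)$ are rational in $z$, by (A2) and (A4). So $Y(a,z)=\sum a_{(j)}z^{-j-1}$, and the residue theorem gives the usual commutator formula for $[a_{(j)},Y(b,w)]$. Antiholomorphic vectors are treated in the same way.

\subsection{Unitary rational CFTs}\label{sec-rational}
Let $V,\bar V$ be unitary strongly rational vertex operator algebras. A \emph{unitary rational CFT} will mean a full field algebra $F$ over $V\otimes\bar V$ in the sense of \cite{HK1}, with $F_{0,0}=\C\one$, which is unitary \cite{AMT} and modular invariant \cite{HK2}. All its vectors are even, and its weights are rational \cite{DLM}.

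Its correlation functions are M\"obius covariant, and they are finite sums of products of conformal blocks and conjugates of conformal blocks. We use Gui's theorem \cite{Gu}: for a $C_2$-cofinite vertex operator algebra, the series obtained by sewing a family of conformal blocks along finitely many pairs of disjoint discs converges absolutely and locally uniformly. By Cauchy's inequalities it converges normally. Together with \cite{HK1} and \cite[Theorem 3.9]{Mo2}, this shows that $F$ is a theory over $\C$.

There are also correlation functions $\langle a_1(z_1)\cdots a_n(z_n)\rangle_{S,S'}$ on the torus $\C/(S\Z+iS'\Z)$, defined as traces with the fields written in the flat coordinate \cite{HK2}. They are symmetric and translation invariant. We use four further properties.
\begin{enumerate}[label=(T\arabic*),leftmargin=*]
\item They do not change if the torus and the points are multiplied by $q$ and each $a_j$ by $q^{\d}$, where $q>0$ or $q=i$.
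\item A product $A$ of fields in an open horizontal strip of $\C/S\Z$ defines a Hilbert--Schmidt operator $\T(A)$ on the completion of $F$. If a torus is cut into $k\geq2$ strips with contents $A_1,\dots,A_k$, the correlation function is $\tr\T(A_1)\cdots\T(A_k)$. There is an antiunitary involution $\Theta$ preserving each $F_\lambda$ such that the reflection $a(z)\mapsto(\Theta a)(\bar z)$ replaces $\T(A)$ by its adjoint.
\item $\lim_{S\to\infty}\langle a_1(z_1)\cdots a_n(z_n)\rangle_{S,S}=Z\,(\one,C(\ba,\bz))$, where $Z=\langle1\rangle_{1,1}\ge1$.
\item If four distinct points vary in a compact set of configurations, there is $M_1$ with $|\langle a_1(z_1)\cdots a_4(z_4)\rangle_{1,1}|\le\prod_jM_1^{1+\Delta_j}\|a_j\|$ for all $a_j$ of dimension $\Delta_j$.
\end{enumerate}
The case $q=i$ of (T1) is modular invariance. Property (T2) follows from unitarity and the convergence of sewing. Property (T3) is the leading term of the operator product expansion on the torus. For (T4), sew the torus to its mirror image along four discs of small radius $r$. The resulting series is the sum of $r^{2\sum\Delta_j}|\langle a_1(z_1)\cdots a_4(z_4)\rangle|^2$ over orthonormal bases, and it is locally bounded by Gui's theorem.

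\section{The formal deformation}

\subsection{The finite part}
Let $C$ be a theory over $R$, and let $\phi\in F_{1,1}\otimes R$ satisfy $\Gamma\phi=0$. By (A3),
$$Y(\phi,w)=\sum_{k,l}w^{k-1}\bar w^{l-1}e^{x\Gamma}\phi_{[k,l]}e^{-x\Gamma},\qquad x=\log|w|^2.$$
The dependence on $x$ is polynomial, of degree bounded in terms of $R$. Define
$$K_r=\pi\sum_k\int^{\log r^2}e^{kx}\,e^{x\Gamma}\phi_{[k,k]}e^{-x\Gamma}\,dx .$$
For $k\neq0$ we take the primitive of the form $e^{kx}$ times a polynomial. For $k=0$ we take the primitive that vanishes at $x=0$. Thus $K_r-K_{r'}=\int_{r'<|w|<r}Y(\phi,w)\,d^2w$.

Let $U$ be a thin annulus around $|w|=r$. For polynomials $p$ of bounded degree and all $k\in\frac1N\Z$,
\begin{equation}\label{dom}
\Big|\int^{\log r^2}e^{kx}p(x)\,dx\Big|\le \text{const}\cdot\int_U|w|^{2k-2}\,|p(\log|w|^2)|\,d^2w .
\end{equation}
Indeed, the left side is at most a constant times $r^{2k}\|p\|$, and $|w|^{2k}\ge r^{2k}$ on one half of $U$. So a series containing $K_r$ between two weight projections is dominated by the same series with $Y(\phi,w)$ in place of $K_r$. That series converges normally by (A4).

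Choose disjoint discs $|w-z_i|\le r_i$ inside the disc $|w|<\rho$, and let $\Omega$ be their complement in that disc. Set $G(w)=C(\phi,w;\ba,\bz)$ and
\begin{equation}\label{Cdot}
\dot C(\ba,\bz)=\int_\Omega G\,d^2w+\sum_iC(\dots;K_{r_i}a_i,z_i;\dots)-K_\rho\, C(\ba,\bz).
\end{equation}
The sums over intermediate weights converge by \eqref{dom}, and the result does not depend on the radii. It is the finite part $\fp\int G$. By this we mean the constant term, as $\eta\to0$, of the integral over $\{|w-z_i|>\eta,\ |w|<1/\eta\}$, expanded in powers of $\eta$ and $\log\eta$.

For any function $G$ with expansions of this kind, let $\res_{z_i}G$ and $\res_\infty G$ be the coefficients of $(\bar w-\bar z_i)^{-1}$ and $\bar w^{-1}$ in the expansions at $z_i$ and $\infty$, omitting terms with logarithms. Stokes' theorem gives
\begin{equation}\label{stokes}
\fp\int\partial_wG=\pi\Big(\res_\infty G-\sum_i\res_{z_i}G\Big).
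\end{equation}

\subsection{The first-order deformation}
Put
$$\dot D=-\pi\phi_{[1,0]},\qquad\dot{\bar D}=-\pi\phi_{[0,1]},\qquad\dot\Gamma=-\pi\phi_{[0,0]}.$$

\begin{prop}\label{prop-first}
The data $C+\epsilon\dot C$, $D+\epsilon\dot D$, $\bar D+\epsilon\dot{\bar D}$, $\Gamma+\epsilon\dot\Gamma$ form a theory over $R[\epsilon]/(\epsilon^2)$.
\end{prop}

\begin{proof}
(A1) Symmetry is clear, and \eqref{Cdot} gives $\dot C(a,0)=0$. Since $Y(\phi,w)\one$ is regular, $K_r\one$ is its ordinary integral over the disc. So the term of a vacuum insertion fills in its disc.

(A2) Differentiate the truncated integral, whose inner circles move with the points. Only finitely many terms of its expansion diverge, and the rest converges locally uniformly. So we may take constant terms:
$$\partial_{z_i}\dot C=\fp\int\partial_{z_i}G-\pi\res_{z_i}G=\dot C(\dots;Da_i,z_i;\dots)+C(\dots;\dot Da_i,z_i;\dots).$$
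Sum over $i$, and use $\sum_i\partial_{z_i}G=DG-\partial_wG$ and \eqref{stokes}. The result is $D\dot C-\pi\res_\infty G=D\dot C+\dot DC$. The barred identities are symmetric.

(A3) Rotations commute with $K_r$. For $q>0$, substitution in the definition of $K_r$ gives
$$q^{\d}K_rq^{-\d}=K_{qr}-\pi\int_0^{\log q^2}e^{x\Gamma}\phi_{[0,0]}e^{-x\Gamma}\,dx.$$
By Duhamel's formula, this says that
\begin{equation}\label{scaleK}
K_{qr}\,q^{\d}+(q^{\d})^{\boldsymbol\cdot}=q^{\d}K_r,
\end{equation}
where the dot denotes the variation caused by $\dot\Gamma$. Compute $\dot C$ at $q\bz$ with the radii $qr_i$ and $q\rho$. Then (A3) for $C$ and \eqref{scaleK} give the claim.

(A4) The circles cut the plane into regions, and each term of the series has one factor $C$ for each region. Its $\epsilon$-coefficient is the sum of the terms in which one factor is replaced by $\dot C$. Evaluate that factor by \eqref{Cdot}, using the boundary circles of its region, small circles around the $z_i$, and one large circle. Three kinds of terms appear.

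First, there are integrals over the regions. Their integrands are the terms of the series (A4) for $C(\phi,w;\ba,\bz)$. These converge normally up to the boundary of each region, since the radii can be varied slightly. They sum to $\int_\Omega G$.

Second, there are the terms with $K_{r_i}$ and $K_\rho$. They sum to the remaining terms of \eqref{Cdot}.

Third, a given circle of radius $r$ and weight $\lambda$ receives $K_rP_\lambda$ from the region outside it and $-P_\lambda K_r$ from the region inside it.

The series of the second and third kinds converge normally. This follows from \eqref{dom} and from (A4) for $C(\phi,w;\ba,\bz)$, with $w$ placed between two concentric circles. So we may rearrange them, and the terms of the third kind cancel on summing over $\lambda$.
\end{proof}

\subsection{The flow}\label{sec-flow}
Let $F$ be a theory over $\C$. Let $\Phi$ be a polynomial function of finitely many structure constants, with values in $F_{1,1}$. It may be constant. Writing a prime for $d/ds$, we solve
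\begin{equation}\label{flow}
C'=\dot C,\quad D'=\dot D,\quad \bar D'=\dot{\bar D},\quad\Gamma'=\dot\Gamma,\qquad\phi=\Phi(C),
\end{equation}
in powers of $s$. Suppose that the solution modulo $s^n$ is a theory and that $\Gamma\phi=0$ modulo $s^n$. Then \eqref{flow} determines the data modulo $s^{n+1}$. The injective homomorphism
$$\C[s]/(s^{n+1})\to\C[s,\epsilon]/(s^n,\epsilon^2),\qquad f\mapsto f+\epsilon f',$$
carries these data to the theory of Proposition \ref{prop-first}. So they form a theory.

We call $\Phi$ \emph{exactly marginal} if $\Gamma\phi=0$ at every step. This expresses the vanishing of the beta function. Suppose that every linear combination $\sum e_i\Phi_i$ of $\Phi_1,\dots,\Phi_m$ is exactly marginal. By induction, the coefficient of $s^k$ in the solution is a homogeneous polynomial of degree $k$ in $e$. Setting $t_i=se_i$ gives a formal family over $\C[[t_1,\dots,t_m]]$.

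\section{Stability of rational theories}

Consider a theory over $\C$ with an inner product for which the $F_\lambda$ are orthogonal. We call it \emph{stable} if there is $M_0\ge1$ such that
\begin{equation}\label{stable}
\|P_\Delta C(\ba,\bz)\|\le M_0^{1+\Delta}r^\Delta\prod_{j=1}^nM_0^{1+\Delta_j}d_j^{-\Delta_j}\|a_j\|
\end{equation}
whenever $n\ge2$, $z_1=0$, and $a_j$ has dimension $\Delta_j$. Here $r=\max_j|z_j|$ and $d_j=\min_{i\ne j}|z_i-z_j|$. A subtheory of a stable theory is stable.

\begin{thm}\label{thm-stable}
Every unitary rational CFT is stable.
\end{thm}

\begin{proof}
\emph{Step 1: the chessboard estimate.} Conjugating the reflection in (T2) by the rotation in (T1) gives a reflection in vertical lines. The two reflections commute.

Let $E$ be a square containing some fields in its interior. For even $k,l$, let $Z_{k,l}(E)$ be the correlation function on the torus made of $k\times l$ copies of $E$, each the mirror image of its neighbors. If $\T$ is the operator of one row, then $Z_{k,l}(E)=\tr(\T^*\T)^{l/2}=\|\T\|_l^l$, where $\|\cdot\|_l$ is the Schatten norm. These norms decrease with $l$. By (T1), the same argument applies to columns. Therefore
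\begin{equation}\label{mono}
Z_{k,k}(E)^{1/k^2}\le Z_{2,2}(E)^{1/4}.
\end{equation}

Fix $S$. For a square $E$ of side $S/k$, with $k$ even, put $\mu(E)=Z_{k,k}(E)^{1/k^2}$. Cut the torus of side $S$ into $k\times k$ squares. H\"older's inequality for Schatten norms, applied to the rows and then to the columns, bounds the absolute value of any correlation function by $\prod_E\mu(E)$. Apply this, with $2k$ in place of $k$, to $Z_{k,k}(E)$ itself. We find that $\mu(E)$ is at most the product of $\mu$ over the four quarters of $E$. Hence
\begin{equation}\label{chess}
|\langle a_1(z_1)\cdots a_n(z_n)\rangle_{S,S}|\le\prod_{E}\mu(E)
\end{equation}
for every partition of the torus into at least four dyadic squares, possibly of different sizes, whose edges avoid the points.

\emph{Step 2: the choice of squares.} Let $S$ be large, and shift the dyadic grid by a uniformly random vector. Let $E_j$ be the largest dyadic square which has side less than $d_j/2$ and contains $z_j$ in the concentric square of half its side. Write $s_j$ for its side.

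The second condition says that two consecutive binary digits differ in each coordinate of $z_j$. It holds with probability $1/4$, independently at each level. So the expected value of $\log(d_j/s_j)$ is at most $\log4+3\log2$. We may therefore fix a shift with
$$\prod_js_j^{-\Delta_j}\le\prod_j(32/d_j)^{\Delta_j}.$$
Each $E_j$ contains only one of the points, so the $E_j$ are disjoint. Complete them to a partition by empty dyadic squares.

An empty square of side $S/k$ has $\mu=Z^{1/k^2}$. So the empty squares together contribute at most $Z$ to \eqref{chess}. By \eqref{mono}, (T1) and (T4),
$$\mu(E_j)\le M_1^{1+\Delta_j}(2s_j)^{-\Delta_j}\|a_j\|.$$
Letting $S\to\infty$ and using (T3), we obtain \eqref{intro} for $(\one,C(\ba,\bz))$.

\emph{Step 3: the outgoing vector.} By (A3) we may assume $r=1$. Let $b$ have dimension $\Delta$, and let $g(z)=1/(2-z)$. By M\"obius covariance,
$$(b,C(\ba,\bz))=\big(\one,C(\tilde b,0;\tilde a_1,g(z_1);\dots;\tilde a_n,g(z_n))\big).$$
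Here $\tilde b$ and $\tilde a_j$ are obtained from $\Theta b$ and $a_j$ by operators $q^{\d}e^{yL_1+\bar y\bar L_1}$ with $|q|\le1$ and $|y|\le2$.

In a unitary $\mathfrak{sl}_2$-module, $\|L_1a\|\le h\|a\|$ for $a$ of weight $h$. So $\tilde a_j$ is a sum of at most $(1+\Delta_j)^2$ vectors, each of a single dimension at most $\Delta_j$ and of norm at most $c^{1+\Delta_j}\|a_j\|$, for an absolute constant $c$. The same holds for $\tilde b$. The new nearest-neighbor distances are at least $d_j/9$ at $g(z_j)$ and at least $1/3$ at $0$. Now \eqref{stable} follows from Step 2, after enlarging $M_0$.
\end{proof}

\section{Convergence}

Let $F$ be stable, and let $\Phi=\sum e_i\Phi_i$ be as in Section \ref{sec-flow}, with $|e_i|\le1$. Fix $\Delta_0\in\frac1N\N$, $\Delta_0\geq2$, so large that the $\Phi_i$ involve only vectors of dimension at most $\Delta_0$. Let $\cL$ be the span of the vectors of dimension at most $\Delta_0$, and let $P$ be the projection onto it. Put
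$$Q=1-P,\qquad\theta=\Delta_0+1/N,\qquad\kappa=\max(10,2M_0^2).$$
The letter $c$ denotes constants that depend only on $N$, $\Delta_0$ and $M_0$.

\subsection{Diagrams}
Let $X$ be an ordered set of at least two points of $\C$. For a nonempty subset $I\subset X$, let $p_I$ be its first point, and put
$$r_I=\max_{z\in I}|z-p_I|,\qquad d_I=\min_{z\in X\setminus I}|z-p_I|.$$
Thus $d_z$ is the distance from $z$ to its nearest neighbor. The numbers $d_z$ and $r_X$ are the \emph{scales} of $X$. Note that $d_J\le2r_I$ if $J\subsetneq I$, and that $d_I,d_J\le|p_I-p_J|$ if $I\cap J=\emptyset$.

A \emph{cluster} is a subset $I\subsetneq X$ with $|I|\geq2$ and $d_I\ge\kappa r_I$. Its length is $\ell_I=\log(d_I/r_I)$, and it is \emph{long} if $d_I\ge\kappa^2r_I$. Any two clusters are nested or disjoint. A \emph{diagram} is a pair $\X=(X,\cN)$, where $\cN$ is a set of clusters. It is long if all clusters in $\cN$ are long.

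Let $\delta_1(w)\le\delta_2(w)$ be the distances from $w$ to the two nearest points of $X$. (The function $\delta_2$ is the local feature size of \cite{Ru}.) Define
$$\nu(\X)=|X|-1+|\cN|,\qquad\Lambda(\X)=\sum_{I\in\cN}\ell_I,\qquad\vol(X)=\int_{|w-p_X|<\kappa r_X}\frac{d^2w}{\delta_2(w)^2}.$$
Since $\delta_2(w)$ differs from $|w-p_X|$ by at most $r_X$, for $\rho\ge\kappa r_X/2$ we have
\begin{equation}\label{tail}
\Big|\int_{|w-p_X|<\rho}\delta_2^{-2}\,d^2w-\vol(X)-2\pi\log(\rho/r_X)\Big|\le c.
\end{equation}

Measure positions from $p_X$, and draw a circle of radius $2r_I$ about $p_I$ for each $I\in\cN$. In the series (A4) for $PC$, keep only the terms in which every circle has dimension greater than $\Delta_0$. In other words, insert $Q$ on every circle. This defines a multilinear map $A(\X)$ from $\cL^X$ to $\cL[[s]]$, which is an iterated remainder of the operator product expansion. We normalize it by the scales:
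$$\hat A(\X)=r_X^{-\d}\circ A(\X)\circ\textstyle\bigotimes_{z\in X}d_z^{\,\d}.$$

Write $f\ll g$ if the norm of each coefficient of the series $f$ is at most the corresponding coefficient of $g$. We will find $M\geq1$ and a convergent series $\sigma(s)$, with nonnegative coefficients and $\sigma(0)=0$, such that $2\Gamma|_{\cL}\ll\sigma$ and
\begin{equation}\label{main}
\hat A(\X)\ll B(\X):=M^{\nu(\X)}e^{-\theta\Lambda(\X)}\exp\big(\sigma\cdot(M\nu(\X)+\vol(X))\big)
\end{equation}
for all diagrams. The bound on $\Gamma$ implies that, on $\cL$,
\begin{equation}\label{power}
q^{\d}\ll\max(1,q)^{\Delta_0}e^{\sigma|\log q|}\qquad(q>0).
\end{equation}

\subsection{Adding a point and collapsing a cluster}
Let $\X$ be long. The discs $|w-z|<d_z/\kappa$ for $z\in X$, the annuli $\kappa r_I<|w-p_I|<d_I/\kappa$ for $I\in\cN$, and the exterior $|w-p_X|>\kappa r_X$ are pairwise disjoint.

For $w\notin X$, define $\X_w$ by appending $w$ as the last point and changing $\cN$ as follows. Replace $I$ by $I\cup\{w\}$ if $w$ lies in the hole of the annulus of $I$. Keep $I$ if $w$ lies outside that annulus. Take both if $w$ lies in it. In addition, add the cluster $\{z,w\}$ if $w$ lies in the disc of $z$, and add the cluster $X$ if $w$ lies in the exterior. Put
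$$u(w)=\log\frac{d_z}{\kappa|w-z|}\ \text{ in the disc of }z,\qquad u(w)=\log\frac{|w-p_X|}{\kappa r_X}\ \text{ in the exterior},$$
and $u(w)=0$ elsewhere.

\begin{lemma}\label{lem-add}
$\X_w$ is a diagram, and
$$\nu(\X_w)\le\nu(\X)+2,\quad\Lambda(\X_w)\ge\Lambda(\X)+u-c,\quad\vol(X\cup\{w\})\le\vol(X)+2\pi u+c.$$
At most six scales of $X$ change. Each changes by a factor at most $\kappa$, except that in the disc of $z$ the scale $d_z$, and in the exterior the scale $r_X$, changes by the factor $\kappa e^u$.
\end{lemma}

\begin{proof}
Since $\X$ is long, all the new sets are clusters. If $w$ lies in the annulus of $I$, the two new lengths add up to $\ell_I$. An added cluster has length $u+\log\kappa$. Every other cluster loses at most $\log\kappa$ in length, and we must bound the total loss.

The clusters that $w$ joins form a chain $I_1\subsetneq I_2\subsetneq\cdots$, with $r_{I_{j+1}}\ge\kappa^2r_{I_j}/2$. Each $r_{I_j}$ grows by at most $\kappa r_{I_1}$. So their total loss is bounded.

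A cluster $I$ that $w$ does not join loses length only if $d_I/\kappa\le|w-p_I|<d_I$. Two such clusters $J\subsetneq I$ would give $|w-p_I|\le d_J+r_I\le3r_I$, which is impossible. For two disjoint ones, $p_Ip_J$ is the longest side of the triangle $wp_Ip_J$, so the angle at $w$ exceeds $\pi/3$. Hence there are at most five such clusters. The same argument shows that at most five of the $d_z$ change.

At a point $y$, the new value of $\delta_2$ is $\min(\delta_2(y),\max(\delta_1(y),|y-w|))$. So $\delta_2(y)^{-2}$ increases by at most
$$\max(\delta_1(w)/2,|y-w|)^{-2}-(|y-w|+\delta_2(w))^{-2}.$$
The integral of this over $y\in\C$ is at most $2\pi\log(\delta_2(w)/\delta_1(w))+c$. If $z$ is the point nearest to $w$, then $\delta_2(w)\le\delta_1(w)+d_z$. So the logarithm is at most $u+c$ in the discs and at most $c$ elsewhere. The bound on the volume now follows from \eqref{tail}.
\end{proof}

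Now let $\X$ be any diagram and $I\in\cN$. Let $\X^I$ consist of $I$ and the clusters of $\cN$ strictly inside it. Let $\X/I$ be obtained by deleting $I\setminus\{p_I\}$ and the clusters contained in $I$. Its point set is written $X/I$.

\begin{lemma}\label{lem-col}
$\X^I$ and $\X/I$ are diagrams, and they are long if $\X$ is. We have
\begin{gather*}
\nu(\X^I)+\nu(\X/I)=\nu(\X)-1,\qquad\Lambda(\X^I)+\Lambda(\X/I)\ge\Lambda(\X)-\ell_I,\\
\vol(I)+\vol(X/I)\le\vol(X)-2\pi\ell_I+c.
\end{gather*}
Two new scales appear, namely $r_I$ in $\X^I$, and $d_I$ at the point $p_I$ of $\X/I$. The others agree with those of $X$, except for at most $c$ that change by a factor at most $2$.
\end{lemma}

\begin{proof}
Deleting points that are not first points of the remaining clusters can only increase their lengths. It can also only increase $\delta_2$. On the disc $|w-p_I|<d_I/2$, compare $X$ with $I$ and use \eqref{tail}. Off that disc, compare $X$ with $X/I$. The disc contributes at most $\pi$ to $\vol(X/I)$. This proves the inequalities.

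Apart from $r_X$, a scale can change only at a point $z\notin I$ whose nearest neighbor lies in $I$. Two such points with $|z'-p_I|\le|z-p_I|$ satisfy
$$|z-z'|\ge|z-p_I|-|z'-p_I|/\kappa.$$
So the angle between them at $p_I$ has cosine at most $\frac12+\frac1\kappa$, and their number is bounded. Each such scale changes by at most $r_I$, which gives the factor $2$. The same holds for $r_X$.
\end{proof}

\subsection{The flow of a long diagram}
Let $\X$ be long. Take the circle of $I$ to have radius $\kappa r_I$. Take the circle of $z$ to have radius $d_z/\kappa$, and the large circle to have radius $\kappa r_X$. Differentiate $A(\X)$ termwise, as in the proof of (A4) in Proposition \ref{prop-first}.

The terms of the third kind no longer cancel. On the circle of $I$ they leave
$$K_{\kappa r_I}Q-QK_{\kappa r_I}=PK_{\kappa r_I}Q-QK_{\kappa r_I}P.$$
For $w$ in the annulus of $I$, split $Y(\phi,w-p_I)Q$ by inserting $Q+P$ on its left. The first part gives $A(\X_w)$. The second integrates to $P(K_{d_I/\kappa}-K_{\kappa r_I})Q$. So what remains on $I$ is $PK_{d_I/\kappa}Q-QK_{\kappa r_I}P$.

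The terms of $QK_rP$ have $k>0$, and those of $PK_rQ$ have $k<0$. Hence
$$QK_rP=\int_{|w|<r}QY(\phi,w)P\,d^2w,\qquad PK_rQ=-\int_{|w|>r}PY(\phi,w)Q\,d^2w.$$
Sums and integrals can be exchanged here, because the terms are summable near $|w|=r$ and each gains a factor of order at least $|w|^{\pm1/N}$, up to logarithms, away from it.

The same formulas apply at the points and at the large circle. There they leave terms $PK_rP$, which combine by \eqref{scaleK} with the derivatives of the normalizing factors. We obtain
\begin{equation}\label{hier}
\begin{aligned}
\hat A(\X)'={}&\sum_{z\in X}\hat A(\X)\circ_zPK_{1/\kappa}P-PK_\kappa P\circ\hat A(\X)+\int_\C[A(\X_w)]\,d^2w\\
&-\sum_{I\in\cN}\int_{|w-p_I|<\kappa r_I}\big[A((\X/I)_w)\circ_{p_I}A(\X^I)\big]\,d^2w\\
&-\sum_{I\in\cN}\int_{|w-p_I|>d_I/\kappa}\big[A(\X/I)\circ_{p_I}A((\X^I)_w)\big]\,d^2w .
\end{aligned}
\end{equation}
The brackets mean that $\phi$ is inserted at $w$, and that the other inputs and the output are normalized by the scales of $X$.

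\subsection{Proof of the estimate}
We prove \eqref{main} and $2\Gamma|_\cL\ll\sigma$ together, by induction on the order in $s$.

\emph{Order zero.} Apply \eqref{stable} to each factor of the series for $A(\X)$. A circle $I$ of dimension $\Delta$ contributes at most $M_0^{2+2\Delta}(r_I/d_I)^\Delta$. Since $M_0^2r_I/d_I\le\frac12$, the sum over $\Delta\ge\theta$ is at most $ce^{-\theta\ell_I}$. Each input and the output contribute at most $c$. So \eqref{main} holds at order zero if $M$ is large.

\emph{Reduction to long diagrams.} Suppose that, through a given order, $2\Gamma|_\cL\ll\sigma$ and \eqref{main} holds for long diagrams. We deduce \eqref{main} for all diagrams by induction on $|\cN|$. If $I\in\cN$ is not long, write $Q=1-P$ on its circle:
$$A(\X)=A(X,\cN\setminus\{I\})-A(\X/I)\circ_{p_I}A(\X^I).$$
Here $\ell_I\le2\log\kappa$. By Lemma \ref{lem-col} and \eqref{power}, both normalized terms are majorized by
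$$cM^{\nu-1}e^{-\theta\Lambda}\exp\big(\sigma\cdot(M(\nu-1)+\vol(X)+c)\big).$$
Their sum is majorized by $B(\X)$ if $M\ge2c$. We now fix $M$.

\emph{The inductive step.} Suppose both bounds hold through order $k$. All majorizations below are meant through that order. We write $\Psi$ for any series
$$\frac{c_1e^{c_1\sigma}}{1-c_1\sigma},$$
where $c_1$ may depend on $M$ and the $\Phi_i$, but not on $\X$, $k$, $e$ or $\sigma$.

The structure constants on $\cL$ are the entries of $\hat A$ for two points at distance one. So $\phi\ll\Psi$ and $2\Gamma'|_\cL\ll\Psi$. In $K_r$, the primitive for $k\neq0$ is obtained by inverting $k+\operatorname{ad}\Gamma$. So $PK_{1/\kappa}P\ll\Psi$ and $PK_\kappa P\ll\Psi$. Thus the first two terms of \eqref{hier} are majorized by $\Psi\nu(\X)B(\X)$.

Consider the third term. The scale of $w$ in $\X_w$ is $\delta_1(w)$. Exact marginality gives
$$\phi=\delta_1(w)^{-2}\,\delta_1(w)^{\d}\phi.$$
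By Lemma \ref{lem-add} and \eqref{power}, changing the other normalizations costs at most $\Psi e^{(\Delta_0+\sigma)u}$. Since $\theta-\Delta_0=1/N$, the same lemma gives
\begin{equation}\label{integrand}
[A(\X_w)]\ll\Psi\,\delta_1(w)^{-2}\,e^{-u/N+(2\pi+1)\sigma u}\,B(\X).
\end{equation}
Off the discs and the exterior we have $u=0$ and $\delta_2\le(1+\kappa)\delta_1$. So that region contributes at most $\Psi\vol(X)B(\X)$. In each disc and in the exterior, $\delta_1^{-2}d^2w\le c\,du\,d\arg$. The integral over $u\ge0$, taken coefficientwise, is $(1/N-(2\pi+1)\sigma)^{-1}$. So these regions contribute at most $\Psi\nu(\X)B(\X)$.

In the fourth term, put $u'=\log(\kappa r_I/|w-p_I|)\geq0$. The function $u$ of the diagram $\X/I$ equals $\ell_I+u'-2\log\kappa$. By Lemmas \ref{lem-add} and \ref{lem-col}, the two diagrams $(\X/I)_w$ and $\X^I$ have
\begin{itemize}
\item total $\nu$ at most $\nu(\X)+1$;
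\item total $\Lambda$ at least $\Lambda(\X)+u'-c$;
\item total volume at most $\vol(X)+2\pi u'+c$.
\end{itemize}
Their normalizations at $p_I$ differ by $(r_I/|w-p_I|)^{\d}$, which is majorized by $\Psi e^{(\Delta_0+\sigma)u'}$. Boundedly many other scales change, by bounded factors. So the integrand satisfies \eqref{integrand}, with $u'$ in place of $u$ and $|w-p_I|$ in place of $\delta_1(w)$. Its integral is majorized by $\Psi B(\X)$.

The fifth term is treated in the same way. Here $u'=\log(\kappa|w-p_I|/d_I)$, the function $u$ of $\X^I$ equals $\ell_I+u'-2\log\kappa$, and the normalizations at $p_I$ differ by $(|w-p_I|/d_I)^{\d}$.

Altogether, for one fixed series $\Psi=\Psi(\sigma)$ of the above form,
$$\hat A(\X)'\ll\Psi(\sigma)\,(M\nu(\X)+\vol(X))\,B(\X),\qquad2\Gamma'|_\cL\ll\Psi(\sigma).$$
Define $\sigma$ by $\sigma'=\Psi(\sigma)$ and $\sigma(0)=0$. It is a convergent series with nonnegative coefficients. The two majorants are then $B(\X)'$ and $\sigma'$. So both bounds hold through order $k+1$ for long diagrams, and hence for all diagrams. This completes the induction.

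The bounds are uniform for $|e_i|\le1$, and $\vol(X)$ is locally bounded. The operators $D$ and $\bar D$ are structure constants, so we may also translate the first point away from the origin. We have proved the following.

\begin{thm}\label{thm-conv}
Let $F$ be a stable theory, for example a unitary rational CFT. Suppose that every linear combination of $\Phi_1,\dots,\Phi_m$ is exactly marginal. For every $\Delta_0$ there is $\varepsilon>0$ with the following property. For all $n$ and all $a_1,\dots,a_n$ of dimension at most $\Delta_0$, the series
$$PC(a_1,z_1;\dots;a_n,z_n)$$
converges on the polydisc $|t_i|<\varepsilon$, locally uniformly in the distinct points $z_j$. So do the matrix entries of $D$, $\bar D$ and $\Gamma$ on $\cL$. The sums satisfy $\|\hat A(\X)\|\le B(\X)$, where $B(\X)$ is evaluated at $s=\max_i|t_i|$.
\end{thm}

\begin{rema}
The identities (A1)--(A3) pass to the sums whenever all vectors involved lie in $\cL$. Suppose a cluster $I$ shrinks while its shape and the other points stay fixed. Then $\vol(X)=2\pi\ell_I+O(1)$. So the operator product expansion truncated at dimension $\Delta_0$ has normalized error $O(e^{-(\theta-2\pi\sigma)\ell_I})$. For small $t$, this exponent exceeds the real part of every deformed dimension that has been kept.
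\end{rema}

\section{Theories with $N=(2,2)$ supersymmetry}

Let $F$ be a theory over $\C$ with a unitary $N=(2,2)$ structure. Thus there are holomorphic vectors $\omega,J,G^\pm$ whose modes satisfy the $N=2$ Neveu--Schwarz relations, with $L_{-1}=D$ and $L_0=h$. In particular, $[J_n,G^\pm_r]=\pm G^\pm_{n+r}$, $\{G^\pm_r,G^\pm_{r'}\}=0$, and
$$\{G^+_r,G^-_{r'}\}=2L_{r+r'}+(r-r')J_{r+r'}\qquad(r,r'=\pm\tfrac12).$$
There are antiholomorphic vectors $\bar\omega,\bar J,\bar G^\pm$ with the same properties. We call these eight vectors the generators.

Let $q,\bar q$ be the eigenvalues of $J_0,\bar J_0$. For signs $\alpha,\bar\alpha$, let $H^{\alpha\bar\alpha}$ be the span of the vectors with $2h=\alpha q$ and $2\bar h=\bar\alpha\bar q$. Unitarity gives $2h\ge|q|$ and $2\bar h\geq|\bar q|$. It also gives
\begin{equation}\label{bps}
G^{\alpha}_{-1/2}=G^{-\alpha}_{1/2}=\bar G^{\bar\alpha}_{-1/2}=\bar G^{-\bar\alpha}_{1/2}=0\quad\text{on }H^{\alpha\bar\alpha}.
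\end{equation}
For $\chi\in H^{\tau\bar\tau}\cap F_{1/2,1/2}$, put
$$\phi=G^{-\tau}_{-1/2}\bar G^{-\bar\tau}_{-1/2}\chi=\gamma_{[1/2,1/2]}\chi,\qquad\gamma=G^{-\tau}_{(-1)}\bar G^{-\bar\tau}\in F_{3/2,3/2}.$$
With $\gamma$ and $\chi$ held fixed, the last expression for $\phi$ is a linear function $\Phi_\chi$ of structure constants of even vectors.

\subsection{The variation of a holomorphic field}
The hypothesis of the next lemma says that the singular part of the product of $a$ and $\phi$ is a total derivative. Compare the criterion of \cite{FGK}.

\begin{lemma}\label{lem-ward}
In the situation of Proposition \ref{prop-first}, let $a\in F_{h,0}$ be holomorphic. Suppose that $a_{(0)}\phi=D\psi$, $a_{(1)}\phi=\psi$, and $a_{(j)}\phi=0$ for $j\ge2$. Then $\dot{\bar D}a=0$, and the mode of $a$ of degree $(k,0)$ has variation $-\pi\psi_{[k,0]}$.
\end{lemma}

\begin{proof}
By \eqref{skew}, $\phi_{[0,1]}a=-a_{(0)}\phi+Da_{(1)}\phi=0$. Let $Y(a,z)_\pm$ be the regular and singular parts of $Y(a,z)$. The commutator formula gives
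$$C(\phi,w;a,z;b,0)=\partial_w\frac{Y(\psi,w)b}{z-w}+Y(a,z)_+Y(\phi,w)b+Y(\phi,w)Y(a,z)_-b .$$
The last two terms have finite part zero, since $\dot C(b',0)=0$ for every $b'$.

Apply \eqref{stokes} to the first term. Let $\sum_j\psi_jw^j$ be the coefficient of $\bar w^{-1}$ in $Y(\psi,w)b$, omitting logarithms. The residue at $z$ is zero. The residues at $0$ and $\infty$ are $\sum_{j\le0}\psi_jz^{j-1}$ and $-\sum_{j\ge1}\psi_jz^{j-1}$. So $\dot Y(a,z)b=-\pi\sum_j\psi_jz^{j-1}$.
\end{proof}

\subsection{Exact marginality}
We show that the flow of any linear combination of the $\Phi_\chi$ preserves the following conditions.
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item For generators $a,b$, the expressions $Y(a,z)b$, $Db$ and $\bar Db$ are undeformed.
\item $L_{-1}=D$, $L_0=h+\Gamma$, and $J_0$ is undeformed. The same holds with bars.
\item The relations \eqref{bps} hold.
\end{enumerate}
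Assume that they hold modulo $s^n$. By (S1), the modes satisfy two supercommuting copies of the original $N=2$ relations. Also $\gamma$ is undeformed, so $\Phi_\chi$ gives $\phi=G^{-\tau}_{-1/2}\bar G^{-\bar\tau}_{-1/2}\chi$ in the deformed theory. Variations are linear in $\phi$, so we may treat one $\chi$ at a time.

All positive modes kill $\chi$, by (S3) and the inequalities on weights and charges. The anticommutator of $G^\tau_{-1/2}$ and $G^{-\tau}_{1/2}$ then gives $L_0\chi=\frac12\chi$. Hence $L_0\phi=\phi$, that is, $\Gamma\phi=0$. So the flow continues to the next order.

Put $\chi'=\bar G^{-\bar\tau}_{-1/2}\chi$. The $N=2$ relations give
$$G^\tau_{-1/2}\phi=2D\chi',\qquad G^\tau_{1/2}\phi=2\chi',\qquad J_0\phi=J_1\phi=L_1\phi=0,$$
and $G^{-\tau}_r\phi=0$ for $r\geq-\frac12$. Higher modes kill $\phi$ because weights are nonnegative. So Lemma \ref{lem-ward} applies, with
$$\psi=\phi\ \text{ for }\omega,\qquad\psi=2\chi'\ \text{ for }G^\tau,\qquad\psi=0\ \text{ for }J\text{ and }G^{-\tau}.$$
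The symmetric statements hold for the antiholomorphic generators. This shows that (S2) is preserved.

For (S1), let $b$ be a generator and let $\psi$ be $\phi$ or $\chi'$. We need to know that $Y(\psi,w)b$ has no term in $\bar w^{-1}$. If $b$ is holomorphic, this is clear from \eqref{skew}. If $b$ is antiholomorphic, then $\psi$ and $b$ satisfy the barred hypothesis of Lemma \ref{lem-ward}, by the computation just made. The term then vanishes as in the first line of the proof of that lemma. So $\dot Y(a,z)b=0$ for holomorphic generators $a$, and $\dot Db=0$. The remaining cases are symmetric.

For (S3), only $G^\tau$ varies among $G^\pm$. The relevant mode on $H^{\alpha\bar\alpha}$ has degree $(k,0)$ with $k=\alpha\tau/2$. Put $l=\bar\alpha\bar\tau/2$. The commutator formula gives
$$\chi'_{[k,0]}=[\bar G^{-\bar\tau}_{l},\chi_{[k,l]}].$$
The operator $\chi_{[k,l]}$ shifts the charges by $(\tau,\bar\tau)$, so it preserves $H^{\alpha\bar\alpha}$. The operator $\bar G^{-\bar\tau}_l$ is one of those in \eqref{bps}, so it kills $H^{\alpha\bar\alpha}$. Therefore the variation $-2\pi\chi'_{[k,0]}$ vanishes on $H^{\alpha\bar\alpha}$. The barred operators are symmetric. This completes the induction.

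\subsection{The deformation is not trivial}
\begin{lemma}\label{lem-nontriv}
In a unitary rational CFT, the map $\phi\mapsto\phi_{[0,0]}$ is injective on $F_{1,1}$.
\end{lemma}

\begin{proof}
Decompose $F$ into irreducible modules $W\otimes\bar W$ for $V\otimes\bar V$. For $m\in W_1$ and $a\in V$, put $m_{(j)}a=\Res_xx^je^{xD}Y(a,-x)m$. By \eqref{skew},
$$(m\otimes\bar m)_{[0,0]}(a\otimes\bar a)=m_{(0)}a\otimes\bar m_{(0)}\bar a.$$
So it suffices to show that $m_{(0)}=0$ implies $m=0$.

Assume $m_{(0)}=0$. On the square-zero extension $V\oplus W$, put
$$\xi(z)=\sum_{j\ge1}\frac{(-1)^{j-1}}{j}z^{-j}m_{(j)}.$$
The commutator formula gives $[\xi(z),Y(a,y)]=Y(\xi(z+y)a,y)$ and $[D,\xi(z)]=-\xi'(z)$. By Li's construction \cite{Li}, these identities make $Y(a+\xi(z)a,z)$ a graded $V$-module structure on $V\oplus W$. It is an extension of $V$ by $W$, and it splits because $V$ is rational.

So the new $L_{-1}$ kills some $\one+m'$ with $m'\in W$. That is, $Dm'+\Res_ze^{zD}\xi(z)\omega=0$. Modulo $DW$, the second term equals $m_{(1)}\omega\equiv m$. Thus $m\in DW_0$, and $DW_0=0$ by unitarity.
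\end{proof}

Choose a basis $\chi_1,\dots,\chi_m$ from the four spaces $H^{\tau\bar\tau}\cap F_{1/2,1/2}$. The corresponding vectors $\phi_i$ are linearly independent. Indeed, $G^\tau_{1/2}\bar G^{\bar\tau}_{1/2}$ sends $\phi_i$ to $\pm4\chi_i$ if $\chi_i$ has type $(\tau,\bar\tau)$, and to zero otherwise. The flow restricts to the even part of $F$. Applying Theorems \ref{thm-stable} and \ref{thm-conv} there, we obtain the following result.

\begin{thm}\label{thm-22}
Let $F$ be a theory with a unitary $N=(2,2)$ structure, whose even part is a subtheory of a unitary rational CFT. Then the vectors $\phi_1,\dots,\phi_m$ generate a family over $\C[[t_1,\dots,t_m]]$ with the following properties.
\begin{enumerate}[leftmargin=*]
\item It preserves both $N=2$ algebras, their central charges, and the relations \eqref{bps}.
\item For every $\Delta_0$, all correlation functions of even fields of dimension at most $\Delta_0$ converge on a common polydisc.
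\item The anomalous dimension operator $\Gamma$ has nonzero derivative at $t=0$ in every direction.
\end{enumerate}
\end{thm}

\begin{rema}
The Neveu--Schwarz sectors of the Gepner models \cite{Ge} satisfy the hypothesis. They are built by simple currents from unitary $N=2$ minimal models, which are rational \cite{Ad,HM}. Their correlation functions are therefore built from conformal blocks as in Section \ref{sec-rational}, and their even parts lie in the modular invariant theories given by the diagonal GSO projection. For the quintic, the four spaces have dimensions $101$, $101$, $1$ and $1$, so $m=204$.

In a real direction, $\phi_{[0,0]}$ is Hermitian and nonzero. So some dimension varies nontrivially with $t$, and it takes irrational values arbitrarily close to the Gepner point.
\end{rema}

\end{document}
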